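\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\mfu}{\mathfrak{u}}
\newcommand{\mfU}{\mathfrak{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\esssup}{ess\,sup}

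\begin{document}

\title{Stochastic Target Games and Uniqueness\\ for Sub-Riemannian Curvature Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider stochastic target games in which both players act on the entire state and the state moves along a given family of vector fields. The dynamic programming equation is a curvature flow whose Hamiltonian is discontinuous at characteristic points. Our main result is a comparison principle for this equation. It holds for all rotation invariant Hamiltonians, without convexity or concavity, in a class of geometries containing every Lie group and every framed contact manifold. It yields the geometric dynamic programming principle and identifies the value of the game as the unique viscosity solution. As a special case, we solve the uniqueness problem for the level set formulation of the horizontal mean curvature flow of compact sets, in the Heisenberg group and in Carnot groups of any step. An explicit example shows that comparison can fail without rotation invariance.
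\end{abstract}

\section{Introduction}

Two players steer a process $X$ which lives on a manifold $E$ and can move only along given vector fields $V_1,\dots,V_m$. The adverse player chooses a control $\alpha$, the controller answers with $\mfu[\alpha]$ according to a non-anticipating strategy $\mfu$, and the state solves the Stratonovich equation
\begin{equation}\label{eq:dyn}
dX(s)=\sum_{i=1}^m V_i(X(s))\circ d\Xi^i_s,\qquad
d\Xi_s=\mu(\mfu[\alpha]_s,\alpha_s)\,ds+\sigma(\mfu[\alpha]_s,\alpha_s)\,dW_s
\end{equation}
with $X(t)=x$. The controller must bring $X(T)$ into a target $\{g\le y\}$ with probability one. The lowest level that she can guarantee is
\begin{equation}\label{eq:v}
v(t,x)=\inf\big\{y\in\R:\ \exists\,\mfu \text{ such that } g(X^{\mfu,\alpha}_{t,x}(T))\le y\text{ a.s. for all }\alpha\big\}.
\end{equation}
We want to know whether $v$ obeys a dynamic programming principle and whether it is determined by a partial differential equation.

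For a single player, Soner and Touzi \cite{ST02} proved a geometric dynamic programming principle (GDP) for target problems. They also found that the corresponding equations are geometric flows, with motion by mean curvature as the basic example; see \cite{ST03} and Buckdahn, Cardaliaguet and Quincampoix \cite{BCQ}. Target games were introduced in \cite{BMN} for constraints in expectation. The almost-sure case was first treated by Bouchard and Nutz \cite{BN}, who replaced the unavailable measurable selection of strategies by a verification argument with smooth supersolutions. Bayraktar and Li \cite{BL} then removed the concavity condition of \cite{BN}. In both papers the controller acts on one scalar component only, the action which cancels the noise is unique and depends continuously on the gradient, and the identification of the value rests on a comparison principle.

These features are absent from the geometric problems which motivate the theory. Write $\nabla\vp=(V_1\vp,\dots,V_m\vp)$ for the horizontal gradient. To stay on a level set of $\vp$, the controller needs $\sigma^\top\nabla\vp=0$. This constraint disappears at the \emph{characteristic points}, where $\nabla\vp=0$, and the Hamiltonian jumps there. If the $V_i$ span the tangent space, these are just the critical points, and comparison is classical \cite{CGG,ES,Il}. Otherwise they occur on perfectly regular level sets. For instance, every smooth sphere in the Heisenberg group has one.

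The model case is the horizontal mean curvature flow
\begin{equation}\label{eq:hmcf}
\partial_\tau w=|\nabla w|\sum_{i=1}^m V_i\Big(\frac{V_iw}{|\nabla w|}\Big),
\end{equation}
which also appears in the Citti--Sarti model of the visual cortex \cite{CS}. Capogna and Citti \cite{CC} constructed viscosity solutions in Carnot groups and proved comparison under additional restrictions on the initial data. Dirr, Dragoni and von Renesse \cite{DDR} obtained solutions from the one-player version of \eqref{eq:v}. Ferrari, Liu and Manfredi \cite{FLM} proved uniqueness for axisymmetric data in the Heisenberg group. Baspinar and Citti \cite{BC} treated groups of step two and the roto-translation group, for a notion of solution adapted to the Riemannian approximation. To our knowledge, uniqueness for the usual notion of solution and general compact initial sets has remained open, even in the first Heisenberg group.

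We prove comparison for \eqref{eq:hmcf}, and for every rotation invariant game \eqref{eq:dyn}, on all Lie groups and framed contact manifolds. The steps are these.
\begin{itemize}
\item[(a)] Deform the squared distance near its characteristic set so that its second horizontal derivatives become almost nonpositive there (Proposition~\ref{prop:test}).
\item[(b)] Use it to double the variables and obtain comparison (Theorem~\ref{thm:comp}).
\item[(c)] Represent the unique solution $w$ as an infimum of piecewise smooth strict supersolutions (Corollary~\ref{cor:cauchy}).
\item[(d)] Show that a successful strategy never leaves $\{w\le y\}$ (Theorem~\ref{thm:gdp1}).
\item[(e)] Construct a successful strategy from any point of $\{w<y\}$ (Theorem~\ref{thm:gdp2}).
\end{itemize}
The new idea is in (a). Because the vector fields do not commute, the deformation pulls the horizontal gradients in the two variables apart. It can be chosen so that, up to admissible errors, they differ by a \emph{rotation}: a Cayley transform of the matrix of brackets. The same rotation annihilates the second order term. The aim of flattening the test function comes from \cite{CGG,ES}, doubling with a right-invariant gauge was used by Wang \cite{Wa}, and logarithmic cut-offs are a classical device (see e.g.\ \cite{BH}). Steps (c)--(e) combine the verification approach of \cite{BN} with Perron-type envelopes as in \cite{BL,CIL}. The change of measure in (d) is taken from \cite{BET,BN}.

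Rotation invariance cannot be dropped: in the second Heisenberg group, comparison fails once the speed in \eqref{eq:hmcf} is multiplied by a suitable smooth positive function of the normal (Proposition~\ref{prop:counter}). We do not know whether our geometric condition, Assumption~\ref{ass:geo}, is needed. Our results on the Cauchy problem concern data which are constant outside a compact set, as in \cite{CGG,ES}.

Section~\ref{sec:game} treats the game, taking the analytic results for granted. These are proved in Section~\ref{sec:comp}, which uses no probability. Section~\ref{sec:mcf} contains the application to \eqref{eq:hmcf} and the counterexample.

\section{Geometric dynamic programming for games along vector fields}\label{sec:game}

After setting up the game, we prove the two halves of the GDP for the solution $w$ of the equation. Together they imply $v=w$.

\subsection{Problem formulation}\label{sec:setup}

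Let $E$ be a connected smooth manifold without boundary. Let $V_1,\dots,V_m$, $m\ge2$, be smooth vector fields which are linearly independent at each point. No bracket condition is required. For smooth $\vp$, set
\[
\nabla\vp=(V_i\vp)_i\in\R^m,\qquad \nabla^2\vp=\tfrac12(V_iV_j\vp+V_jV_i\vp)_{ij}\in\Sym^m,
\]
where $\Sym^m$ is the space of symmetric matrices. Matrices carry the operator norm.

\begin{assumption}\label{ass:geo}
There is a Riemannian metric on $E$ such that any geodesic which is orthogonal to $V_1,\dots,V_m$ at one of its points is orthogonal to them everywhere.
\end{assumption}

This metric is auxiliary, and the $V_i$ need not be orthonormal for it.

\begin{assumption}\label{ass:rho}
There is a smooth $\rho:E\to[0,\infty)$ with compact sublevel sets such that $\nabla\rho$ and $\nabla^2\rho$ are bounded.
\end{assumption}

\begin{remark}\label{rem:ex}
(i) Both assumptions hold if $E$ is a Lie group and the $V_i$ are left-invariant. Indeed, their flows are right translations. They are therefore Killing fields for any \emph{right}-invariant metric, and $\langle\dot c,V_i\rangle$ is constant along each geodesic $c$. For Assumption~\ref{ass:rho}, let $\ell$ be the distance to the identity in a left-invariant Riemannian metric, let $k$ be a smooth compactly supported probability density for the left Haar measure, and put $\rho(x)=\int\ell(xh)k(h)\,dh$. Each iterated left-invariant derivative of $\rho$ has the form $\int(\ell(xh)-\ell(x))\tilde k(h)\,dh$ with $\tilde k$ smooth and compactly supported. It is bounded because $|\ell(xh)-\ell(x)|\le\ell(h)$.

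(ii) Assumption~\ref{ass:geo} holds if the $V_i$ span the kernel of a contact form $\vartheta$. Let $V_0$ be the Reeb field and declare $V_0,\dots,V_m$ orthonormal. By Koszul's formula, the acceleration of a Reeb orbit has components $-\vartheta([V_0,V_i])=d\vartheta(V_0,V_i)=0$. So the geodesics in question are the Reeb orbits. Assumption~\ref{ass:rho} is trivial if $E$ is compact.
\end{remark}

Fix $T>0$ and write $\D=[0,T]\times E$. Let $W$ be the canonical $d$-dimensional Brownian motion and $\mathbb F^t$ the augmented filtration of its increments after $t$. Let $U$ and $A$ be compact metric spaces, and let $\mu:U\times A\to\R^m$ and $\sigma:U\times A\to\R^{m\times d}$ be continuous. The sets $\Uc^t$ and $\Ac^t$ consist of the $\mathbb F^t$-predictable processes with values in $U$ and $A$.

A strategy $\mfu\in\mfU^t$ is a map $\Ac^t\to\Uc^t$ such that, for all $s,\alpha,\alpha'$, the processes $\mfu[\alpha]$ and $\mfu[\alpha']$ agree on $[t,s]$ a.s.\ on the event $\{\alpha=\alpha'\text{ on }[t,s]\}$. A family $(\theta^\alpha)_{\alpha\in\Ac^t}$ of $[t,T]$-valued stopping times is \emph{non-anticipating} if $\theta^\alpha\wedge s=\theta^{\alpha'}\wedge s$ a.s.\ on the same event.

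With $\Lc^{u,a}(p,M)=\mu(u,a)\cdot p+\frac12\Tr[\sigma\sigma^\top(u,a)M]$, the solution $X=X^{\mfu,\alpha}_{t,x}$ of \eqref{eq:dyn} satisfies
\begin{equation}\label{eq:ito}
d\vp(s,X(s))=\big(\partial_t\vp+\Lc^{\mfu[\alpha]_s,\alpha_s}(\nabla\vp,\nabla^2\vp)\big)ds+\nabla\vp^\top\sigma(\mfu[\alpha]_s,\alpha_s)\,dW_s .
\end{equation}
Taking $\vp=\rho$ shows that it does not explode. Throughout,
\[
g:E\to\R\ \text{ is continuous, and constant outside a compact set.}
\]
We say that $\mfu\in\mfU^t$ \emph{secures} $y$ from $(t,x)$ if $g(X^{\mfu,\alpha}_{t,x}(T))\le y$ a.s.\ for all $\alpha\in\Ac^t$. Thus $v(t,x)$ is the infimum of the levels that can be secured. The Hamiltonian of the game is
\begin{equation}\label{eq:F}
F(p,M)=\sup_{a\in A}\min_{u\in N(p,a)}\Lc^{u,a}(p,M),\qquad N(p,a)=\{u\in U:\sigma(u,a)^\top p=0\}.
\end{equation}

\begin{assumption}\label{ass:iso}
The sets $N(p,a)$ are nonempty, and $F(Pp,PMP^\top)=F(p,M)$ for all $p\ne0$, $M\in\Sym^m$ and $P\in SO(m)$.
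\end{assumption}

For example, let $\mu=0$, let $u=(n,b)$ where $n$ ranges over the unit sphere, and let $\sigma(u,a)=(I-nn^\top)\sigma_0(b,a)$ with $\sigma_0$ invertible. Then $F(p,M)=G(\Pi M\Pi)$, where $\Pi$ is the projection onto $p^\perp$ and $G(M)=\sup_a\min_b\frac12\Tr[\sigma_0\sigma_0^\top M]$. Any rotation invariant $G$ of this form is allowed, whether or not it is convex or concave.

The equation to be studied is
\begin{equation}\label{eq:pde}
-\partial_tw=F(\nabla w,\nabla^2w)\ \text{ on }[0,T)\times E,\qquad w(T,\cdot)=g .
\end{equation}
Let $F^*$ and $F_*$ be the semicontinuous envelopes of the restriction of $F$ to $\{p\neq0\}$. An upper semicontinuous $w$ is a \emph{subsolution} if $w(T,\cdot)\le g$ and, for all smooth $\vp$,
\[
-\partial_t\vp\le F^*(\nabla\vp,\nabla^2\vp)
\]
at each local maximum of $w-\vp$ relative to $[0,T)\times E$. Supersolutions are defined symmetrically with $F_*$.

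It is useful to ask for less at characteristic points. Fix any constant $K\ge\sup(|\mu|+\frac12\Tr[\sigma\sigma^\top])$. We speak of a \emph{weak} subsolution, respectively supersolution, if at points with $\nabla\vp=0$ we only require
\begin{equation}\label{eq:weak}
-\partial_t\vp\le K\lambda_{\max}(\nabla^2\vp)^+,\qquad\text{respectively}\qquad -\partial_t\vp\ge-K\lambda_{\min}(\nabla^2\vp)^- .
\end{equation}

Finally, a smooth $\vp$ is \emph{strict} at a point if $-\partial_t\vp>F^*(\nabla\vp,\nabla^2\vp)$ there. This is an open condition. Let $\Sc$ be the set of bounded continuous $\psi$ on $\D$ such that $\psi(T,\cdot)>g$ and, near each point of $\D$, $\psi$ is the minimum of finitely many strict functions. The next statement is all that we need from Section~\ref{sec:comp}.

\begin{lemma}\label{lem:pde}
Under Assumptions~\ref{ass:geo}--\ref{ass:iso}, $w:=\inf\Sc$ is a bounded continuous viscosity solution of \eqref{eq:pde}. It lies above every bounded weak subsolution and below every bounded weak supersolution.
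\end{lemma}

\begin{proof}
For $p\ne0$, the set $N(p,a)$ depends only on the direction of $p$. Hence \eqref{eq:F} satisfies \eqref{eq:struct} and \eqref{eq:geom} below, and Corollary~\ref{cor:cauchy} applies.
\end{proof}

For the rest of this section, Assumptions~\ref{ass:geo}--\ref{ass:iso} are in force and $w$ is this solution.

\subsection{First half of the principle: the lower bound}

\begin{theorem}[GDP1]\label{thm:gdp1}
If $\mfu$ secures $y$ from $(t,x)$ and $\alpha\in\Ac^t$, then almost surely
\[
w(s,X^{\mfu,\alpha}_{t,x}(s))\le y\quad\text{for all }s\in[t,T].
\]
\end{theorem}

\begin{proof}
Call $(s,x',y)\in\D\times\R$ \emph{visited} if $x'$ is in the support of the law of $X^{\mfu,\alpha}_{t,x}(s)$ for some $(t,x)$ with $t\le s$, some $\mfu$ securing $y$ from $(t,x)$, and some $\alpha$. Such a triple has $y\ge\min g$, and $(s,x',\max g)$ is always visited. For $z\in\D$, let $\underline w(z)$ be the least $y$ such that $(z,y)$ is a limit of visited triples. This function is bounded and lower semicontinuous. Using rational times and the continuity of paths, we see that the assertion holds with $\underline w$ in place of $w$. By Lemma~\ref{lem:pde}, it remains to show that $\underline w$ is a weak supersolution.

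\emph{Step 1.} Fix $x_0\in E$ and $\eta>0$. Choose a smooth $\chi:E\to[0,1]$ with $\chi(x_0)=1$ and compact support in $\{g>g(x_0)-\eta\}$. Let $(s,x',y)$ be visited, with $\chi(x')>1/2$, and let $X$ be a corresponding state process. By \eqref{eq:ito}, the conditional expectation of $\chi(X(T))$ at time $s$ exceeds $1/2-C(T-s)$ with positive probability, where $C$ depends only on $\chi$ and the coefficients. For $s$ close to $T$, this forces $y\ge g(x_0)-\eta$. Hence $\underline w(T,\cdot)\ge g$.

\emph{Step 2.} Let $\underline w-\vp$ have a strict local minimum, equal to zero, at $z_0\in[0,T)\times E$, and suppose that the weak supersolution inequality fails. Formula \eqref{eq:F} gives $F(0,M)\ge-K\lambda_{\min}(M)^-$. So, whether or not $\nabla\vp(z_0)$ vanishes, there is $a_0\in A$ such that
\[
\ell_u:=\partial_t\vp+\Lc^{u,a_0}(\nabla\vp,\nabla^2\vp)
\]
is positive at $z_0$ for all $u\in N(\nabla\vp(z_0),a_0)$. It follows that there are a constant $C$ and an open neighborhood $B$ of $z_0$, with compact closure in $[0,T)\times E$, such that
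\begin{equation}\label{eq:drift}
\ell_u\ge-C|\sigma(u,a_0)^\top\nabla\vp|\quad\text{on }B,\text{ for all }u\in U .
\end{equation}
Otherwise \eqref{eq:drift} would fail with $C=k$ at points $z_k\to z_0$ and actions $u_k\to u$. As $\ell$ is locally bounded, the limit would satisfy $u\in N(\nabla\vp(z_0),a_0)$ and $\ell_u(z_0)\le0$. After shrinking $B$, we also have $\underline w\ge\vp+\zeta$ on its relative boundary, for some $\zeta>0$.

There is a visited triple $(s,x',y)$ with $(s,x')\in B$ and $y-\vp(s,x')<\zeta/2$. For the corresponding play, the event
\[
\Omega_0=\{(s,X(s))\in B,\ y-\vp(s,X(s))<\zeta/2\}
\]
has positive probability. Replace the adverse control by $a_0$ after time $s$. This changes neither $X(s)$ nor the fact that the strategy secures $y$. Let $\tau$ be the first exit time of $(\cdot,X)$ from $B$ after $s$. By \eqref{eq:ito}, \eqref{eq:drift} and Girsanov's theorem with a kernel bounded by $C$, the process $y-\vp(\cdot,X)$ on $[s,\tau]$, restricted to $\Omega_0$, is a bounded supermartingale under an equivalent measure. It starts below $\zeta/2$. It ends at or above $\zeta$, since $y\ge\underline w(\tau,X(\tau))$. This is a contradiction.
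\end{proof}

\subsection{Second half of the principle: construction of strategies}

The natural feedback depends on the direction of the horizontal gradient, so it is singular at characteristic points. We avoid solving a singular equation by cancelling the noise only up to an error proportional to the margin that is left.

\begin{theorem}[GDP2]\label{thm:gdp2}
Let $\mfu_0\in\mfU^t$ and let $(\theta^\alpha)$ be non-anticipating. If
\[
w(\theta^\alpha,X^{\mfu_0,\alpha}_{t,x}(\theta^\alpha))<y\quad\text{a.s. for all }\alpha\in\Ac^t,
\]
then some $\mfu\in\mfU^t$, equal to $\mfu_0$ up to $\theta^\alpha$, secures $y$ from $(t,x)$.
\end{theorem}

\begin{proof}
\emph{Step 1.} Fix a Riemannian distance on $\D$, and let $\psi\in\Sc$. There are a countable, locally finite family of compact sets $B_j\subset\D$ and smooth functions $\vp_j$ such that $\vp_j$ is strict and dominates $\psi$ near $B_j$, and each $z\in\D$ belongs to some $B_j$ with $\vp_j(z)=\psi(z)$.

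For $z\in B_j$ and $a\in A$, let $\hat u_j(z,a)$ minimize $\Lc^{u,a}(\nabla\vp_j(z),\nabla^2\vp_j(z))$ over $u\in N(\nabla\vp_j(z),a)$. Since $U$ is compact and $N$ has a closed graph, $\hat u_j$ can be chosen Borel \cite[Proposition 7.33]{BS}. The minimum is at most $F^*(\nabla\vp_j(z),\nabla^2\vp_j(z))$; at characteristic points this follows from $N(0,a)=U$. Strictness is uniform on $B_j$. Hence there is $r_j>0$ such that, for $z\in B_j$, $a\in A$ and $z'$ within distance $r_j$ of $z$,
\begin{equation}\label{eq:frozen}
\vp_j(z')\ge\psi(z'),\qquad \partial_t\vp_j(z')+\Lc^{\hat u_j(z,a),a}(\nabla\vp_j(z'),\nabla^2\vp_j(z'))\le0 .
\end{equation}

\emph{Step 2.} By Lindel\"of's theorem, $w$ is the infimum of a sequence in $\Sc$. Play $\mfu_0[\alpha]$ on $[t,\theta^\alpha]$, and let $\psi$ be the first member of the sequence with $\psi(\theta^\alpha,X(\theta^\alpha))<y$. From then on, proceed in stages.

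A stage begins at a time $\tau$ and a point $z=(\tau,X(\tau))$ with $\psi(z)<y$. Take the first $j$ with $z\in B_j$ and $\vp_j(z)=\psi(z)$, and put $\Delta(s)=y-\vp_j(s,X(s))$. Play $\hat u_j(z,\alpha_s)$ for $s>\tau$, up to the first time at which $s=T$, or $(s,X(s))$ is at distance $r_j$ from $z$, or
\[
|\nabla\vp_j(s,X(s))-\nabla\vp_j(z)|\ge\Delta(s).
\]
During the stage, $\sigma^\top\nabla\vp_j(z)=0$. By \eqref{eq:ito} and \eqref{eq:frozen}, $\Delta$ has nonnegative drift and martingale part $\int\Delta\,\beta\cdot dW$, where $|\beta|\le\sup|\sigma|$. From one stage to the next, $\Delta$ can only jump upwards, since $\vp_j\ge\psi$. Set $\beta=0$ outside the stages. Then, throughout all stages,
\[
\Delta(s)\ge\Delta(\theta^\alpha)\exp\Big(\int_{\theta^\alpha}^s\beta\cdot dW-\frac12\int_{\theta^\alpha}^s|\beta|^2\,dr\Big).
\]
So each stage can be followed by another, and $\Delta$ is bounded away from zero on almost every path.

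The stages cannot accumulate. To see this, extend the control by a constant after their supremum. The resulting path is uniformly continuous on $[t,T]$ and meets only finitely many $B_j$. By the lower bound on $\Delta$, every stage ending before $T$ requires a displacement which is bounded below along this path. Thus $T$ is reached after finitely many stages, and $y>\psi(T,X(T))>g(X(T))$.

On the event $\{\alpha=\alpha'\text{ on }[t,s]\}$, the two constructions agree up to time $s$. This follows by induction over the stages, using the local character of stochastic integrals. We have therefore defined an element of $\mfU^t$.
\end{proof}

\begin{corollary}\label{cor:game}
The value function $v$ is continuous and is the unique bounded viscosity solution of \eqref{eq:pde}. If $(\theta^{\mfu,\alpha})_\alpha$ is non-anticipating for each $\mfu\in\mfU^t$, then
\[
v(t,x)=\inf_{\mfu\in\mfU^t}\ \sup_{\alpha\in\Ac^t}\ \esssup_\omega\ v\big(\theta^{\mfu,\alpha},X^{\mfu,\alpha}_{t,x}(\theta^{\mfu,\alpha})\big).
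\]
\end{corollary}

\begin{proof}
Theorem~\ref{thm:gdp1} with $s=t$ gives $w\le v$, and Theorem~\ref{thm:gdp2} with $\theta^\alpha=t$ gives $v\le w$. The two theorems then give the two inequalities in the formula.
\end{proof}

\section{On the comparison principle at characteristic points}\label{sec:comp}

From now on, $F:(\R^m\setminus\{0\})\times\Sym^m\to\R$ need not come from a game. We assume that, for some $K>0$,
\begin{equation}\label{eq:struct}
\begin{gathered}
F(p,M)\le F(p,M')\ \text{ if }M\le M',\qquad |F(p,M)|\le K(|p|+|M|),\\
|F(p,M)-F(p',M')|\le K(|p-p'|+|M-M'|)\ \text{ if }p/|p|=p'/|p'|,\\
F(Pp,PMP^\top)=F(p,M)\ \text{ for all }P\in SO(m).
\end{gathered}
\end{equation}
Besides curvature flows, this covers the normalized $q$-Laplacians for $1\le q\le\infty$. These conditions imply that $F$ is continuous and that
\[
-K(|p|+\lambda_{\min}(M)^-)\le F(p,M)\le K(|p|+\lambda_{\max}(M)^+).
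\]
So the extensions of $F$ to $p=0$ given by \eqref{eq:weak} are upper and lower semicontinuous, respectively. In particular, ordinary sub- and supersolutions are weak ones, and the weak inequalities pass to limits of jets.

Fix a relatively compact open set $\Oc\subset E$, and let $r=r(x,y)$ be the distance for the metric of Assumption~\ref{ass:geo}. We write $V_i^x$ and $V_i^y$ for $V_i$ acting on the first and second variable, and for $\xi,\eta\in\R^m$ we set
\[
Z_{\xi,\eta}=\sum_i\xi_iV_i^x+\sum_i\eta_iV_i^y .
\]

\begin{proposition}\label{prop:test}
Let Assumption~\ref{ass:geo} hold. There are $r_0,C>0$ with the following property. For each $\delta\in(0,1]$ there are a constant $C_\delta$ and, for all small $\eps>0$, smooth functions $\Phi_\eps$ on
\[
\Nc=\{(x,y)\in\overline\Oc\times\overline\Oc:\ r\le r_0\}
\]
which converge uniformly to $r^2/(2\delta)$ as $\eps\to0$. At each point of $\Nc$, the vectors $p=\nabla_x\Phi_\eps$ and $p'=-\nabla_y\Phi_\eps$ satisfy one of two alternatives:
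\begin{enumerate}
\item $p=p'=0$, and $Z_{\xi,0}^2\Phi_\eps\le C\delta$ and $Z_{0,\xi}^2\Phi_\eps\le C\delta$ for all unit vectors $\xi$;
\item $p,p'\neq0$, and there is $P\in SO(m)$ with $Pp/|p|=p'/|p'|$ such that, for all unit vectors $\xi$,
\[
\max\big\{\big||p|-|p'|\big|,\ Z_{\xi,P\xi}^2\Phi_\eps\big\}\le Cr^2/\delta+C_\delta\,\eps .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The constants $c,C$ and those in $O(\cdot)$ are independent of $\delta$ and $\eps$. The constants $C_\delta$ and those in $O_\delta(\cdot)$ may depend on $\delta$. Take $r_0$ so small that the exponential map is a diffeomorphism on balls of radius $2r_0$ centered near $\overline\Oc$. Put
\[
\Phi=\frac{r^2}{2\delta},\qquad h=\nabla_x\Phi,\qquad h'=-\nabla_y\Phi .
\]

\emph{Step 1: the two gradients are proportional.} Use $(x,\zeta)$ as coordinates, where $y=\exp_x\zeta$, and let $\zeta'$ be the final velocity of the geodesic $s\mapsto\exp_x(s\zeta)$, $s\in[0,1]$. Then
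\[
\delta h_i=-\langle\zeta,V_i(x)\rangle,\qquad \delta h'_i=-\langle\zeta',V_i(y)\rangle .
\]
Decompose $\zeta=\zeta^\parallel+\zeta^\perp$, where $\zeta^\parallel$ is the orthogonal projection on the span of the $V_i(x)$. Note that $\zeta^\parallel$ is a linear function of $\delta h$. Assumption~\ref{ass:geo} says that $h'(x,\zeta^\perp)=0$, so
\[
h'(x,\zeta)=\int_0^1D_\zeta h'(x,\zeta^\perp+s\zeta^\parallel)\,\zeta^\parallel\,ds .
\]
Moreover $D_\zeta h'=D_\zeta h$ at $\zeta=0$. Hence there is a smooth matrix field $R$, independent of $\delta$, such that
\begin{equation}\label{eq:R}
h'=Rh,\qquad R=I\text{ on the diagonal.}
\end{equation}
This is the only use of Assumption~\ref{ass:geo}. On a Lie group, one can take $R\equiv I$.

\emph{Step 2: derivatives of $\Phi$.} Define the matrix $L$ by $L_{ij}=V_j^xh_i$, and write $L=S+J$ with $S$ symmetric and $J$ antisymmetric. On the diagonal, $\delta L$ is the Gram matrix of the $V_i$. After decreasing $r_0$, we have
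\begin{equation}\label{eq:sizes}
S\ge\frac c\delta I,\qquad |L|\le\frac C\delta,\qquad |h|+|J|\le\frac{Cr}\delta\le\frac c\delta .
\end{equation}
Let $|\xi|,|\eta|\le1$, write $Z=Z_{\xi,\eta}$, and set
\[
\eta'=R^\top\eta,\qquad \Lambda=L\xi-L^\top\eta' .
\]
Derivatives in $x$ and in $y$ commute. Thus $V_k^yh_i=-V_i^x(Rh)_k=-(RL)_{ki}+O(|h|)$, which gives
\begin{equation}\label{eq:Zh}
Zh=\Lambda+O(|h|).
\end{equation}
The field $Z_{\xi,\xi}$ is tangent to the diagonal, so $ZR=O(r+|\xi-\eta|)$ by \eqref{eq:R}. Therefore
\begin{equation}\label{eq:ZPhi}
Z\Phi=(\xi-\eta')\cdot h,\qquad Z^2\Phi=(\xi-\eta')\cdot\Lambda+O\big(|h|(r+|\xi-\eta|)\big).
\end{equation}

\emph{Step 3: the deformation.} Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Define
\[
\theta=\chi(\eps\log|h|),\qquad \Gamma=(\delta I+\theta S)^{-1},\qquad
\Phi_\eps=\Phi-\frac\theta2\,h\cdot\Gamma h,
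\]
with $\theta=1$ where $h=0$. These functions are smooth. The correction is supported in $\{|h|\le e^{-1/\eps}\}\subset\{|h|\le\eps\}$, so $\Phi_\eps\to\Phi$ uniformly.

The first and second derivatives of $\theta$ are $O_\delta(\eps/|h|)$ and $O_\delta(\eps/|h|^2)$. When we differentiate the correction, each term containing a derivative of $S$, a second derivative of $h$, or the remainder in \eqref{eq:Zh} carries an additional factor $|h|\le\eps$. Hence
\begin{align*}
Z\Phi_\eps&=(\xi-\eta'-\theta\Gamma\Lambda)\cdot h+O_\delta(\eps|h|),\\
Z^2\Phi_\eps&=(\xi-\eta'-\theta\Gamma\Lambda)\cdot\Lambda+O\big(|h|(r+|\xi-\eta|)\big)+O_\delta(\eps),
\end{align*}
and all remainders vanish where $h=0$. The same vector appears in both lines. By the choice of $\Gamma$, it equals
\begin{equation}\label{eq:key}
\xi-\eta'-\theta\Gamma\Lambda=\Gamma\big[(\delta I-\theta J)\xi-(\delta I+\theta J)\eta'\big].
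\end{equation}
In particular,
\begin{equation}\label{eq:pp}
p=(\delta I+\theta J)\Gamma h+O_\delta(\eps|h|),\qquad p'=R(\delta I-\theta J)\Gamma h+O_\delta(\eps|h|).
\end{equation}

\emph{Step 4: points with $h=0$.} Here $p=p'=0$ and $\theta=1$. We have $2\,\xi\cdot L\xi\le\xi\cdot\Gamma^{-1}\xi+L\xi\cdot\Gamma L\xi$ and $\xi\cdot\Gamma^{-1}\xi=\delta|\xi|^2+\xi\cdot L\xi$. Thus
\[
Z_{\xi,0}^2\Phi_\eps=\xi\cdot L\xi-L\xi\cdot\Gamma L\xi\le\delta|\xi|^2 .
\]
The same computation with $L^\top$ gives $Z_{0,\eta}^2\Phi_\eps\le\delta|\eta'|^2$. This is alternative (i).

\emph{Step 5: points with $h\neq0$.} Since $J$ is antisymmetric, the Cayley transform
\[
Q=(\delta I-\theta J)(\delta I+\theta J)^{-1}
\]
belongs to $SO(m)$. Also $|h|\le C_\delta|(\delta I+\theta J)\Gamma h|$. For small $\eps$, \eqref{eq:R} and \eqref{eq:pp} therefore give $p\neq0$ and
\[
|p'-Qp|\le\kappa|p|,\qquad\text{where }\kappa=Cr+C_\delta\eps .
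\]
We may assume $\kappa\le1/2$, by decreasing $r_0$ and then $\eps$. So $p'\neq0$. Composing $Q$ with a small planar rotation, we find $P\in SO(m)$ with $Pp/|p|=p'/|p'|$ and $|P-Q|\le C\kappa$.

Let $\xi$ be a unit vector and $\eta=P\xi$. Then $\eta'=Q\xi+e$ with $|e|\le C\kappa$, and the vector \eqref{eq:key} reduces to $-\Gamma(\delta I+\theta J)e$. Next, expanding the products shows that
\[
L(\delta I+\theta J)-L^\top(\delta I-\theta J)=2\,\Gamma^{-1}J .
\]
Consequently $\Lambda=2\,\Gamma^{-1}J(\delta I+\theta J)^{-1}\xi-L^\top e$, and
\[
(\xi-\eta'-\theta\Gamma\Lambda)\cdot\Lambda=-2\,e\cdot JQ\xi+e\cdot(\delta I-\theta J)\Gamma L^\top e .
\]
By \eqref{eq:sizes}, $|(\delta I-\theta J)\Gamma|\le(\delta+\theta|J|)/(\delta+\theta c/\delta)\le1$. The last display is thus at most
\[
C(\kappa r+\kappa^2)/\delta\le Cr^2/\delta+C_\delta\eps .
\]

It remains to bound the remainder $|h|(r+|\xi-\eta|)$ and the difference $||p|-|p'||\le\kappa|p|$. If $\theta>0$, then $|h|\le\eps$ and both are $O_\delta(\eps)$. If $\theta=0$, then $Q=I$, so $|\xi-\eta|\le C\kappa$, while $|p|\le Cr/\delta+C_\delta\eps$. Both quantities are again at most $Cr^2/\delta+C_\delta\eps$. This proves alternative (ii).
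\end{proof}

We come to the main result. In it, the terms weak sub- and supersolution refer only to the differential inequalities on $[0,T)\times\Oc$.

\begin{theorem}\label{thm:comp}
Let Assumption~\ref{ass:geo} and \eqref{eq:struct} hold, and let $\Oc\subset E$ be open and relatively compact. Let $w_1$ be upper semicontinuous and $w_2$ lower semicontinuous on $[0,T]\times\overline\Oc$. Suppose that $w_1$ is a weak subsolution and $w_2$ a weak supersolution of $-\partial_tw=F(\nabla w,\nabla^2w)$. If $w_1\le w_2$ on $(\{T\}\times\overline\Oc)\cup([0,T]\times\partial\Oc)$, then $w_1\le w_2$ on $[0,T]\times\overline\Oc$.
\end{theorem}

\begin{proof}
Otherwise there is $\gamma>0$ such that $w_1-w_2-\gamma(T-t)$ has a positive maximum. Consider
\begin{equation}\label{eq:double}
w_1(t,x)-w_2(s,y)-\gamma(T-t)-\frac{(t-s)^2}{2\delta}-\frac{r(x,y)^2}{2\delta}
\end{equation}
on $[0,T]^2\times\Nc$. The usual penalization argument \cite[Section 3]{CIL} shows that, for small $\delta$, all maximizers satisfy
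\begin{equation}\label{eq:interior}
t,s<T,\qquad x,y\in\Oc,\qquad r<r_0,\qquad r^2/\delta<\omega(\delta),
\end{equation}
where $\omega(\delta)\to0$ as $\delta\to0$. Fix such a $\delta$ and replace $r^2/(2\delta)$ in \eqref{eq:double} by $\Phi_\eps$. As $\eps\to0$, the new maximizers accumulate only at the old ones. They therefore satisfy \eqref{eq:interior} for small $\eps$. Take one of them, and let $p,p'$ be as in Proposition~\ref{prop:test}.

We apply the Crandall--Ishii lemma \cite[Theorem 3.2]{CIL} in charts around $(t,x)$ and $(s,y)$. Let $\mathcal H$ be the Hessian of the full penalty. For each $\lambda>0$, the lemma gives a limit of superjets of $w_1$ and a limit of subjets of $w_2$. Their first order parts are those dictated by the penalty, and their Hessians satisfy $\operatorname{diag}(N_1,-N_2)\le\mathcal H+\lambda\mathcal H^2$. Let $M$ and $M'$ be the horizontal Hessians of these two jets. Evaluate the matrix inequality on the vector $Z_{\xi,\eta}$. The first order terms which turn coordinate Hessians into horizontal ones are the same on both sides. For $\lambda$ small enough, we get
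\begin{equation}\label{eq:CI}
\xi\cdot M\xi-\eta\cdot M'\eta\le Z_{\xi,\eta}^2\Phi_\eps+\eps\qquad\text{for all }|\xi|,|\eta|\le1 .
\end{equation}
The time derivatives of the two jets are $q-\gamma$ and $q$, where $q=(t-s)/\delta$.

In alternative (i), \eqref{eq:CI} gives $M\le(C\delta+\eps)I$ and $M'\ge-(C\delta+\eps)I$. Subtracting the two inequalities \eqref{eq:weak} yields $\gamma\le2K(C\delta+\eps)$.

In alternative (ii), put $b=C\omega(\delta)+(C_\delta+1)\eps$. Taking $\eta=P\xi$ in \eqref{eq:CI} gives $M\le P^\top M'P+bI$. The vectors $p$ and $P^\top p'$ have the same direction, and their lengths differ by at most $b$. By the viscosity inequalities and \eqref{eq:struct},
\[
\gamma\le F(p,M)-F(p',M')=F(p,M)-F(P^\top p',P^\top M'P)\le2Kb .
\]
Letting $\eps\to0$, we obtain $\gamma\le2KC(\delta+\omega(\delta))$ in either case. This is false for small $\delta$.
\end{proof}

For the Cauchy problem, we use in addition that the Hamiltonian is geometric:
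\begin{equation}\label{eq:geom}
F(\lambda p,\lambda M+\lambda' pp^\top)=\lambda F(p,M)\qquad\text{for all }\lambda>0,\ \lambda'\in\R .
\end{equation}

\begin{corollary}\label{cor:cauchy}
Let Assumptions~\ref{ass:geo} and~\ref{ass:rho}, \eqref{eq:struct} and \eqref{eq:geom} hold. Then every bounded weak subsolution of \eqref{eq:pde} lies below every bounded weak supersolution. Moreover, $\inf\Sc$ is a bounded continuous viscosity solution of \eqref{eq:pde}.
\end{corollary}

\begin{proof}
\emph{Step 1: comparison.} Let $w_1$ and $w_2$ be the sub- and supersolution, and let $g=g_\infty$ outside the compact set $B$. For $x_0\in E$, put
\[
k(t,x)=\sqrt{1+(\rho(x)-\rho(x_0))^2}+C_1(T-t),
\]
where $C_1\ge K(|\nabla k|+|\nabla^2k|)$ is chosen independently of $x_0$. Let $\Theta$ be smooth, nondecreasing and unbounded, with $\Theta=0$ on $(-\infty,1+C_1T]$ and $\Theta(2+C_1T)\ge\sup|g-g_\infty|$. For $\eta>0$, set
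\[
\vp=g_\infty+\eta(1+T-t)+\Theta(k),\qquad\text{so that}\qquad-\partial_t\vp=\eta+C_1\Theta'(k).
\]
Where $\nabla\vp\neq0$, \eqref{eq:geom} gives $F(\nabla\vp,\nabla^2\vp)\le C_1\Theta'(k)$. Where $\nabla\vp=0$, either $\nabla k=0$ or $\Theta'(k)=\Theta''(k)=0$. In both cases $\nabla^2\vp=\Theta'(k)\nabla^2k$, so $K\lambda_{\max}(\nabla^2\vp)^+\le C_1\Theta'(k)$. Hence $w_1-\vp$ can attain its maximum only at time $T$. It does attain it, because $\vp$ has compact sublevel sets.

If $\rho(x_0)\ge\rho_1:=\max_B\rho+2+C_1T$, then $\vp(T,\cdot)>g$. Thus $w_1\le\vp$, and letting $\eta\to0$ gives $w_1(\cdot,x_0)\le g_\infty$. The operator $\tilde F(p,M)=-F(-p,-M)$ has the same properties as $F$, so likewise $w_2(\cdot,x_0)\ge g_\infty$. Now apply Theorem~\ref{thm:comp} with $\Oc=\{\rho<\rho_1\}$.

\emph{Step 2: $w=\inf\Sc$ is a subsolution.} The class $\Sc$ contains $\psi_0=\max g+1+T-t$ and is stable under finite minima. Its members are supersolutions, so they dominate the constant $\min g$ by Step~1. Thus $w$ is bounded and upper semicontinuous.

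Suppose that $w-\vp$ has a strict local maximum, equal to zero, at $z_0\in[0,T)\times E$, and that $\vp$ is strict at $z_0$. Choose a small neighborhood $B'$ of $z_0$, with compact closure in $[0,T)\times E$, such that $\vp$ is strict on the closure and $\vp>w$ on the relative boundary $\partial B'$. By compactness there are $\psi\in\Sc$ and $\eta>0$ with $\psi<\vp-\eta$ on $\partial B'$. Replacing $\psi$ by $\psi\wedge(\vp-\eta)$ in $B'$ produces a member of $\Sc$ which is smaller than $w$ at $z_0$. This is impossible.

For the terminal condition, fix $x_0$ and $\eta>0$. Take a small closed coordinate ball $B''$ around $x_0$ on which $g<g(x_0)+\eta$, and consider
\[
\vp=g(x_0)+\eta+C_2|x-x_0|^2+C_3(T-t).
\]
For large $C_2$ and any $C_3\ge0$, it exceeds $\psi_0$ on $[0,T]\times\partial B''$. For large $C_3$ it is also strict on $[0,T]\times B''$. Gluing it to $\psi_0$ as above shows that $w(T,x_0)\le g(x_0)+\eta$.

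\emph{Step 3.} Apply Step~2 to $\tilde F$ and $-g$, and change signs. This gives a bounded supersolution $w'$ of \eqref{eq:pde} which is a supremum of bounded subsolutions. Step~1 yields $w\le w'$. It also shows that each of these subsolutions lies below each member of $\Sc$, so $w'\le w$. Hence $w=w'$ is a continuous solution.
\end{proof}

\section{Horizontal mean curvature flow}\label{sec:mcf}

Take $d=m$ and $\mu=0$, let $A$ be a singleton, let $U$ be the unit sphere of $\R^m$, and put $\sigma(n)=\sqrt2\,(I-nn^\top)$. For $p\neq0$, the only actions which cancel the noise are $\pm\nu$, where $\nu=p/|p|$. Therefore
\[
F(p,M)=\Tr M-\nu\cdot M\nu ,
\]
and \eqref{eq:pde} becomes \eqref{eq:hmcf} in the time variable $\tau=T-t$.

Two definitions of viscosity solution are common for this equation. One uses the envelopes $F^*$ and $F_*$. The other, from \cite{ES,CC}, requires at characteristic points that the inequality hold for some $\nu$ with $|\nu|\le1$. Both imply \eqref{eq:weak} with $K=m$, and the first implies the second. The next result therefore holds for both, with the same solution.

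\begin{corollary}\label{cor:mcf}
Let $E$ be a connected Lie group, for instance a Carnot group of any step, and let $V_1,\dots,V_m$ be linearly independent left-invariant fields. More generally, let Assumptions~\ref{ass:geo} and~\ref{ass:rho} hold. Let $g$ be continuous and constant outside a compact set.
\begin{enumerate}
\item Comparison holds for bounded viscosity sub- and supersolutions of \eqref{eq:hmcf} with initial value $g$. There is exactly one bounded solution $w$ on $[0,\infty)\times E$, and it is continuous.
\item We have $w(\tau,x)=\inf_{n}\esssup_\omega g(X^n_{0,x}(\tau))$, where $n$ ranges over the unit vector processes which are predictable in the Brownian filtration.
\item Let $\tilde w$ be the solution for another such datum $\tilde g$, and let $g,\tilde g$ be positive outside a compact set. If $\{g\le0\}\subset\{\tilde g\le0\}$, then $\{w(\tau,\cdot)\le0\}\subset\{\tilde w(\tau,\cdot)\le0\}$ for all $\tau$. The same holds with $<$ in place of $\le$. In particular, the evolution of a compact set does not depend on the function chosen to describe it.
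\end{enumerate}
\end{corollary}

\begin{proof}
Parts (i) and (ii) follow from Remark~\ref{rem:ex} and Corollaries~\ref{cor:cauchy} and~\ref{cor:game}, since $T$ is arbitrary. For (iii), compactness shows that each set $\{\tilde g\le\eta\}$ with $\eta>0$ contains a set $\{g\le\eta'\}$ with $\eta'>0$. In the version with strict inequalities, each set $\{g\le-\eta\}$ is contained in a set $\{\tilde g\le-\eta'\}$. In both cases the claim follows from (ii).
\end{proof}

In Euclidean space, the speed may be multiplied by any smooth positive function of the normal without affecting comparison \cite{CGG}. This is not so here. Let $E=\R^2\times\R^2\times\R$, with coordinates $(x,y,z)$, be the second Heisenberg group with the left-invariant fields
\[
V_i=\partial_{x_i},\qquad V_{2+i}=\partial_{y_i}+x_i\partial_z,\qquad i=1,2 .
\]
Put $\gamma(n)=(1+130(n_1^2+n_2^2))^{-1}$ and $\sigma(n)=\sqrt{2\gamma(n)}\,(I-nn^\top)$. This target problem has the Hamiltonian
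\begin{equation}\label{eq:aniso}
F(p,M)=\gamma(\nu)\,(\Tr M-\nu\cdot M\nu),
\end{equation}
which satisfies \eqref{eq:geom} and all of \eqref{eq:struct} except rotation invariance.

\begin{proposition}\label{prop:counter}
For \eqref{eq:aniso}, the conclusion of Theorem~\ref{thm:comp} fails when $\Oc$ is the Euclidean unit ball and $T$ is small, even for two smooth viscosity solutions.
\end{proposition}

\begin{proof}
With $\tau=T-t$, let
\[
w_1=z+\tfrac12|y|^2+\tau,\qquad \hat w=z+\tfrac12|x|^2+2x\cdot y+3|y|^2+\tfrac12\tau .
\]
In blocks of size two,
\begin{align*}
\nabla w_1&=\begin{pmatrix}0\\x+y\end{pmatrix},&\nabla^2w_1&=\begin{pmatrix}0&\frac12I\\ \frac12I&I\end{pmatrix},\\
\nabla\hat w&=\begin{pmatrix}x+2y\\3(x+2y)\end{pmatrix},&\nabla^2\hat w&=\begin{pmatrix}I&\frac52I\\ \frac52I&6I\end{pmatrix}.
\end{align*}
Away from characteristic points, $F$ equals $1\cdot(2-1)=1$ on $w_1$ and $\frac1{14}(14-7)=\frac12$ on $\hat w$. So both functions solve the equation classically on a dense set. By \eqref{eq:geom}, so does $w_2=e^{\hat w}-1$. Passing to the limit from that set shows that $w_1$ and $w_2$ are viscosity solutions for the envelopes $F^*$ and $F_*$. Finally,
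\[
w_2-w_1=(e^{\hat w}-1-\hat w)+\tfrac12|x+2y|^2+\tfrac12|y|^2-\tfrac12\tau .
\]
At $\tau=0$ this is nonnegative and vanishes only at the origin. It is therefore positive on $[0,T]\times\partial\Oc$ if $T$ is small. At the origin it equals $e^{\tau/2}-1-\tau$, which is negative for small $\tau>0$.
\end{proof}

\end{document}
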